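\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\med}{\mathrm{med}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{\bf Sharp Thresholds in Random Geometric Graphs\\ via Total Variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study monotone properties of the random geometric graph on $n$ uniform points of $[0,1]^d$, $d\ge 2$, as the connection radius grows. We show that the largest possible width of the window in which the probability of such a property climbs from $\eps$ to $1-\eps$ is of order $(\log(1/\eps)/n)^{1/d}$. This removes the powers of $\log n$ from the upper bounds of Goel, Rai and Krishnamachari (2005), and closes the gap left in their work. We also show that every monotone property has a threshold function, and that the threshold is sharp unless, along a subsequence, the critical radius is of order $n^{-(k+1)/(kd)}$ for an integer $k\ge1$. Each of these exceptional scales does carry a coarse threshold. The proofs measure the dependence of a property on the position of one point by its total variation.
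\end{abstract}

\section{Introduction}

In the random geometric graph $G_{n,r}$, one draws independent uniform points $X_1,\ldots,X_n$ from $\Omega=[0,1]^d$ and joins two of them when their Euclidean distance is at most $r$. The model goes back to \citet{gilbert1961} and is a standard description of wireless networks and of neighborhood graphs in data analysis \citep{penrose2003}. Its average degree is of order
\[
\delta := nr^d .
\]

A \emph{monotone property} is a family $\cA$ of graphs on $n$ vertices that is closed under isomorphism and under adding edges. We always assume that $\cA$ contains the complete graph and not the edgeless graph. Put
\[
r_{\cA}(\eps) := \inf\{r : \P(G_{n,r}\in\cA)\ge\eps\},
\qquad
w_{\cA}(\eps) := r_{\cA}(1-\eps)-r_{\cA}(\eps).
\]
We call $w_\cA(\eps)$ the \emph{threshold width}. A sequence of properties $(\cA_n)$ has a \emph{sharp threshold} if $r_{\cA_n}(1-\eps)/r_{\cA_n}(\eps)\to1$ for every fixed $\eps\in(0,1/4]$, and a \emph{coarse threshold} otherwise.

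For Erd\H{o}s--R\'enyi graphs the general theory of thresholds is well developed. The corresponding ratio is always bounded \citep{bollobas1987}, and coarse thresholds occur only at rational powers of $n$ \citep{friedgut1999}. For geometric graphs in dimension $d\ge2$, the best general result we know is due to \citet{goel2005}. For fixed $\eps$ they prove
\begin{equation}
\label{eqn:grk}
n^{-1/d}\;\lesssim\;\sup_{\cA} w_{\cA}(\eps)\;\lesssim\; n^{-1/d}\cdot
\begin{cases}
(\log n)^{3/4}, & d=2,\\
(\log n)^{1/d}, & d\ge3.
\end{cases}
\end{equation}
This leaves the order of the width undetermined. It also guarantees a sharp threshold only when $\delta\gg(\log n)^{3/2}$ in the plane, or $\delta \gg\log n$ in higher dimensions. It therefore gives no such guarantee at the scale where the graph becomes connected, at the scale where it percolates, or at any smaller scale.

In this paper we determine the order of the width, and the exact list of scales at which a coarse threshold is possible. Our starting point is the two-sample test of \citet{green2024}, which measures discrepancies against functions of bounded total variation (TV). Their analysis uses TV in two ways: through a Sobolev inequality, and to control the error made by averaging a function over cells of side $(\log n/n)^{1/d}$. We apply both devices to a different function. Freeze all points but one, and view a smoothed indicator of $\{G_{n,r}\in\cA\}$ as a function of the position of the remaining point. The expected TV of this function is at most $2/n$ times the derivative in $r$ of the smoothed probability. Every upper bound in terms of TV thus becomes a lower bound on the steepness of the threshold.

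\subsection{Illustrative example}

Let $H_n$ be any connected graph with between $2$ and $n$ vertices, and let $\cA_n$ be the property of containing a copy of $H_n$. If $H_n$ is a triangle, the number of copies at the threshold is asymptotically Poisson and the threshold is coarse. If $H_n$ is a cycle on $n/2$ vertices, or a tree on $\log\log n$ vertices, or a spanning tree of some prescribed shape, then locating the threshold is a separate problem for each choice of $H_n$.

Our results decide sharpness without locating the threshold. Corollary~\ref{cor:containment} shows that the threshold of $\cA_n$ is sharp if and only if the number of vertices of $H_n$ tends to infinity.

\subsection{Outline and summary}

Section~\ref{sec:tv} concerns symmetric functions of $n$ independent points. Theorem~\ref{thm:entropy} bounds the entropy of such a function by its total variation, with a constant of order $n^{-1/d}$. Theorem~\ref{thm:concentration} deduces a concentration inequality with tail $\exp(-cnt^d)$.

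Section~\ref{sec:width} determines the threshold width.
\begin{itemize}
\item Theorem~\ref{thm:upper} shows that $w_\cA(\eps)\lesssim(\log(1/\eps)/n)^{1/d}$ for every monotone property.
\item Theorem~\ref{thm:lower} shows that this is attained, jointly in $n$ and $\eps$.
\end{itemize}

Section~\ref{sec:sharp} treats the ratio $r_\cA(1-\eps)/r_\cA(\eps)$.
\begin{itemize}
\item Theorem~\ref{thm:bounded} gives a quantitative sharp threshold when the average degree is bounded but at least $n^{-o(1)}$.
\item Theorem~\ref{thm:classification} shows that the ratio is always bounded, and that it tends to one unless $\delta\asymp n^{-1/k}$ along a subsequence for some integer $k\ge1$.
\end{itemize}

Section~\ref{sec:extensions} discusses other domains and models. Proofs are in the appendix.

\subsection{Related work}

The upper bound in~\eqref{eqn:grk} comes from matching two independent samples so that the longest matched distance is small. The logarithms are those of the optimal bottleneck matching \citep{leighton1989,shor1991}, and so cannot be removed within that argument. For recent work on the planar matching problem see \citet{cheng2026}. In dimension one, \citet{goel2005} obtain the optimal width, and \citet{mccolm2004} proves that every monotone property has a threshold function. We know of no earlier proof of the latter statement for $d\ge2$.

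\citet{bradonjic2014} characterize sharp thresholds for Poisson geometric graphs in terms of the intensity of points, for properties that are preserved by adding vertices. Our parameter is the radius, the number of vertices is fixed, and properties need only be preserved by adding edges. \citet{perkins2025} surveys threshold phenomena in these and other models.

Several ingredients of our proofs are borrowed. The use of TV follows \citet{green2024}, although we do not invoke their theorems and the underlying Sobolev inequality is classical. The bound on the entropy of one coordinate of an exchangeable law goes back to \citet{csiszar1984}. Expected total variations of sections are closely related to the geometric influences of \citet{keller2012}. Deducing sharpness from symmetry is the idea of \citet{friedgut1996}, and we use it through an inequality of \citet{talagrand1994}. Discretizing a Poisson process for this purpose is familiar in continuum percolation \citep{bollobas2006,ahlberg2018}. Comparing the derivatives of a probability in two parameters is the method of \citet{aizenman1991}.

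\subsection{Notation}

Throughout, $d\ge2$, $n\ge2$ and $d'=d/(d-1)$. The letters $c,C$ denote positive constants that may change from line to line, and depend only on $d$ unless we say otherwise. We write $X=(X_1,\ldots,X_n)$, and $G(x,r)$ for the geometric graph of radius $r$ on a finite configuration $x$. For a Lipschitz function $g$ on a cube $\Delta$ we put $\TV(g;\Delta)=\int_\Delta\|\nabla g\|$, and $\TV(g)=\TV(g;\Omega)$. For a positive function $F$ on $\Omega^n$ we put $\Ent(F)=\E[F\log F]-\E F\log\E F$, where $F$ is evaluated at $X$.

\section{Total Variation of Symmetric Functions}
\label{sec:tv}

Call $F:\Omega^n\to\R$ \emph{symmetric} if it is unchanged by permuting the $n$ points. For Lipschitz $F$, let $\nabla_iF\in\R^d$ be the gradient in the $i$th point, and define
\[
\mathcal V(F):=\E\sum_{i=1}^n\|\nabla_iF(X)\|.
\]
If $F$ is symmetric, then $\mathcal V(F)=n\,\E\,\TV\big(F(\cdot,X_2,\ldots,X_n)\big)$.

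\begin{theorem}
\label{thm:entropy}
Let $a\in(0,1)$, and let $F:\Omega^n\to[a,1]$ be symmetric and Lipschitz. Then
\[
\Ent(F)\le C\Big(\frac{\log(1/a)}{n}\Big)^{1/d}\,\mathcal V(F).
\]
\end{theorem}

Symmetry is essential here, as functions of $X_1$ alone show. The proof reveals the points one at a time. While $m$ points remain hidden, symmetry forces each of them to carry at most a share $1/m$ of the available entropy. The Sobolev inequality converts a small entropy into a small ratio of entropy to total variation.

\begin{theorem}
\label{thm:concentration}
Let $R:\Omega^n\to\R$ be symmetric, with
\begin{equation}
\label{eqn:lipschitz}
|R(x)-R(y)|\le\max_i\|x_i-y_i\|\quad\text{for all }x,y\in\Omega^n .
\end{equation}
Let $\med$ be a median of $R(X)$. Then for all $t>0$,
\[
\P\big(|R(X)-\med|>t\big)\le4\exp(-cnt^d).
\]
\end{theorem}

\begin{remark}
Take $R$ to be the bottleneck matching distance from the sample to a given set of configurations of probability $1/2$. Theorem~\ref{thm:concentration} says that a typical sample can be moved into this set by displacing each point by $O(n^{-1/d})$. Moving it onto one independently drawn configuration costs an extra power of $\log n$. This difference is the source of our improvement on~\eqref{eqn:grk}.
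\end{remark}

\section{Optimal Threshold Width}
\label{sec:width}

\subsection{Upper bound}

Define the \emph{critical radius} $R_\cA(x)=\min\{r\ge0:G(x,r)\in\cA\}$, so that $r_\cA(\eps)$ is the $\eps$-quantile of $R_\cA(X)$. It is symmetric because $\cA$ is closed under isomorphism. If every point moves by at most $t$, then every distance changes by at most $2t$. Hence $R_\cA/2$ satisfies~\eqref{eqn:lipschitz}. Theorem~\ref{thm:concentration} and the trivial bound $R_\cA\le\sqrt d$ now give the following.

\begin{theorem}
\label{thm:upper}
For every monotone property $\cA$ and every $\eps\in(0,1/4]$,
\[
w_\cA(\eps)\le C\min\Big\{1,\Big(\frac{\log(1/\eps)}{n}\Big)^{1/d}\Big\}.
\]
\end{theorem}

In particular, with $\delta=nr_\cA(\eps)^d$,
\begin{equation}
\label{eqn:dense}
\frac{r_\cA(1-\eps)}{r_\cA(\eps)}\le1+C\Big(\frac{\log(1/\eps)}{\delta}\Big)^{1/d}.
\end{equation}
The threshold is therefore sharp whenever the average degree diverges, however slowly.

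\subsection{Lower bound}

For fixed $\eps$, the matching lower bound is the left side of~\eqref{eqn:grk}. The next statement adds the dependence on $\eps$.

\begin{theorem}
\label{thm:lower}
There is $\eps_0>0$, depending only on $d$, such that the property $\cA$ of being complete satisfies, for all $\eps\in(0,\eps_0]$,
\[
w_\cA(\eps)\ge c\min\Big\{1,\Big(\frac{\log(1/\eps)}{n}\Big)^{1/d}\Big\}.
\]
\end{theorem}

Together, Theorems~\ref{thm:upper} and~\ref{thm:lower} determine $\sup_\cA w_\cA(\eps)$ up to a factor depending only on $d$, for all $n$ and all $\eps\le\eps_0$.

\section{Sharp and Coarse Thresholds}
\label{sec:sharp}

\subsection{Bounded average degree}

When $\delta$ is bounded, \eqref{eqn:dense} no longer gives sharpness. In this range a positive fraction of the cube lies at distance more than $r$ from the sample, and a point placed there is isolated. We exploit this to prove a second bound.

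\begin{theorem}
\label{thm:bounded}
Fix $K\ge1$ and $\eps\in(0,1/4]$. There are constants $C$ and $\kappa_0$, depending only on $d,K,\eps$, for which the following holds. Let $\cA$ be a monotone property, and put
\[
\delta=nr_\cA(\eps)^d,\qquad\kappa=\frac{\log n}{\log(e+1/\delta)}.
\]
If $\delta\le K$ and $\kappa\ge\kappa_0$, then
\[
\frac{r_\cA(1-\eps)}{r_\cA(\eps)}\le1+C\,\frac{\log\kappa}{\kappa^{1-1/d}}.
\]
\end{theorem}

The proof has two parts. First, adding a fraction $O(\log\kappa/\kappa)$ of new points makes the property very likely. Second, a TV estimate shows that new points can be exchanged for a larger radius, at a rate of $O(\kappa^{1/d})$. The product of these two quantities is small because $d\ge2$.

\subsection{Classification of coarse scales}

Only the range in which $\delta$ is polynomially small remains. There the components have bounded size and can be counted. Combining the three ranges gives our main result on sharpness.

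\begin{theorem}
\label{thm:classification}
Let $d\ge2$.
\begin{enumerate}
\item[(a)] For each $\eps\in(0,1/4]$ there is a constant $C(d,\eps)$ such that
$r_\cA(1-\eps)\le C(d,\eps)\,r_\cA(\eps)$
for every $n$ and every monotone property $\cA$.
\item[(b)] Let $(\cA_n)$ be a sequence of monotone properties, and put $\bar\delta_n=nr_{\cA_n}(1/2)^d$. If
\[
\big|\log(n\bar\delta_n^{\,k})\big|\to\infty\quad\text{for every integer }k\ge1,
\]
then $(\cA_n)$ has a sharp threshold.
\end{enumerate}
\end{theorem}

Equivalently, a coarse threshold forces $r_{\cA_n}(1/2)\asymp n^{-(k+1)/(kd)}$ along a subsequence, for some $k\ge1$. The next corollary shows that none of these scales can be dropped.

\begin{corollary}
\label{cor:containment}
Let $H_n$ be a connected graph with $v_n\in[2,n]$ vertices, and let $\cA_n$ be the property of containing a copy of $H_n$. Then $(\cA_n)$ has a sharp threshold if and only if $v_n\to\infty$. If $H_n$ is a fixed graph on $k+1$ vertices, the threshold is coarse and $\bar\delta_n\asymp n^{-1/k}$.
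\end{corollary}

\section{Extensions}
\label{sec:extensions}

\subsection{Other domains and models}

The proofs of Theorems~\ref{thm:entropy}--\ref{thm:upper} use the uniform law on the cube only through the Sobolev inequality~\eqref{eqn:sobolev}. They therefore hold on any bounded connected Lipschitz domain, for any density bounded away from $0$ and $\infty$, with constants depending on the domain and on those bounds. Theorem~\ref{thm:upper} uses the graph only through the Lipschitz property of $R_\cA$. It therefore also holds for other norms, and for monotone properties of random \v{C}ech and Vietoris--Rips complexes.

\subsection{The width at a given scale}

The property in Theorem~\ref{thm:lower} has a critical radius of order one. We have not determined the largest width among properties with a prescribed small critical radius. In particular, we do not claim that the rate in Theorem~\ref{thm:bounded} is optimal.

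\appendix

\section{Proof of Theorem~\ref{thm:entropy}}

For $0\le j\le n$ let $F_j(x_1,\ldots,x_j)=\E F(x_1,\ldots,x_j,X_{j+1},\ldots,X_n)$. For $j\ge1$ and $y\in\Omega^{j-1}$ define
\[
\rho_{j,y}(x)=\frac{F_j(y,x)}{F_{j-1}(y)},\qquad h_j(y)=\int_\Omega\rho_{j,y}\log\rho_{j,y}.
\]
The function $\rho_{j,y}$ is a Lipschitz probability density on $\Omega$. Evaluating all functions at the sample, we have
$\E[F_j\log F_j]-\E[F_{j-1}\log F_{j-1}]=\E[F_{j-1}h_j]$.
Summing over $j$ gives
\begin{equation}
\label{eqn:chain}
\Ent(F)=\sum_{j=1}^n\E[F_{j-1}h_j].
\end{equation}
We bound $h_j(y)$ in two ways. Write $\rho=\rho_{j,y}$ and $m=n-j+1$.

\paragraph{Bound from symmetry.}
The function $\varphi(z)=F(y,z)/F_{j-1}(y)$ is a probability density on $\Omega^m$, and $\varphi\le1/a$. By symmetry, each of its $m$ marginals equals $\rho$. Relative entropy is nonnegative, so
\[
0\le\int\varphi\log\frac{\varphi}{\rho^{\otimes m}}=\int\varphi\log\varphi-mh_j(y)\le\log(1/a)-mh_j(y).
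\]
Thus $h_j(y)\le\log(1/a)/m$.

\paragraph{Bound from total variation.}
Since $1<d'\le2$, we have $t\log t-t+1\le C|t-1|^{d'}$ for all $t\ge0$. Indeed, the left side is at most $(t-1)^2$ when $t\le2$, and at most $t\log t$ when $t\ge2$. By the Sobolev inequality~\eqref{eqn:sobolev},
\[
h_j(y)^{1/d'}\le C\|\rho-1\|_{L^{d'}(\Omega)}\le C\,\TV(\rho).
\]

\paragraph{Completing the proof.}
Since $1/d+1/d'=1$, the two bounds give
\[
h_j(y)\le C\Big(\frac{\log(1/a)}{m}\Big)^{1/d}\TV(\rho_{j,y}).
\]
By Jensen's inequality and symmetry,
\[
\E\big[F_{j-1}\TV(\rho_{j,(X_1,\ldots,X_{j-1})})\big]=\E\|\nabla_jF_j\|\le\E\|\nabla_jF\|=\mathcal V(F)/n.
\]
Substitute these into~\eqref{eqn:chain} and use $\sum_{m=1}^nm^{-1/d}\le d'n^{1-1/d}$. \qed

\section{Proof of Theorem~\ref{thm:concentration}}

At an interior point where $R$ is differentiable, move each $x_i$ by the same small distance in the direction of $\nabla_iR$. Then~\eqref{eqn:lipschitz} gives $\sum_i\|\nabla_iR\|\le1$, and this holds almost everywhere. For $s<t$ let $\psi$ equal $1$ on $(-\infty,s]$, equal $0$ on $[t,\infty)$, and be linear in between. Then
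\begin{equation}
\label{eqn:ramp}
\mathcal V(\psi(R))\le\frac{\P(R<t)}{t-s}.
\end{equation}
Let $Q(a)=\inf\{t:\P(R\le t)\ge a\}$, so that $\P(R<Q(a))\le a\le\P(R\le Q(a))$.

\paragraph{The tail.}
Let $a=2^{-j}$ with $j\ge7$. Put $s=Q(a)$ and $t=Q(2a)$, and suppose $s<t$. The function $F=a+(1-a)\psi(R)$ takes values in $[a,1]$, has $\E F\le3a$, and equals $1$ with probability at least $a$. In the formula $\Ent(F)=\E[F\log(F/\E F)-F+\E F]$ the integrand is nonnegative. Keeping only the event $\{F=1\}$,
\[
\Ent(F)\ge a\Big(\log\frac1{3a}-1\Big)\ge\frac a2\log\frac1a .
\]
By~\eqref{eqn:ramp}, $\mathcal V(F)\le2a/(t-s)$. Theorem~\ref{thm:entropy} therefore yields
\begin{equation}
\label{eqn:tail}
Q(2^{-j+1})-Q(2^{-j})\le Cn^{-1/d}j^{1/d-1}.
\end{equation}
This is also trivially true when $s=t$.

\paragraph{The center.}
Put $s=Q(2^{-6})$ and $t=\med$, and suppose $s<t$. The function $F=(1+\psi(R))/2$ equals $1$ with probability at least $2^{-6}$, and equals $1/2$ with probability at least $1/2$. The second derivative of $u\log u$ is at least $1$ on $(0,1]$, so $\Ent(F)\ge\Var(F)/2\ge c$. Theorem~\ref{thm:entropy} with $a=1/2$, together with~\eqref{eqn:ramp}, gives $\med-Q(2^{-6})\le Cn^{-1/d}$.

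\paragraph{Completing the proof.}
Adding~\eqref{eqn:tail} over $7\le j\le J$, we obtain $\med-Q(2^{-J})\le C(J/n)^{1/d}$ for every integer $J\ge1$. Hence
\[
\P\big(R<\med-C(J/n)^{1/d}\big)\le2^{-J},
\]
which also holds for $J=0$. Taking $J=\lfloor nt^d/C^d\rfloor$ gives $\P(R<\med-t)\le2e^{-cnt^d}$. The same argument applies to $-R$. \qed

\section{Proof of Theorem~\ref{thm:lower}}

Here $R_\cA(X)$ is the diameter of the sample. Let $\eps\le1/e$ and
\[
t=\tfrac14\min\{1,(\log(1/\eps)/n)^{1/d}\}.
\]
The $2^d$ cubes of side $t$ at the corners of $\Omega$ are all empty with probability
\[
(1-(2t)^d)^n\ge\exp(-2n(2t)^d)\ge\eps.
\]
In that case every point has a coordinate in $[t,1-t]$, so the squared diameter is at most $d-1+(1-t)^2\le d-t$. Therefore $r_\cA(\eps)\le\sqrt d-t/(2\sqrt d)$.

Now let $s=t/(8d)$, so that $ns^d\ge(32d)^{-d}$. Two given opposite corner cubes of side $s$ are both occupied with probability at least
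\[
\big(1-(1-s^d)^{\lfloor n/2\rfloor}\big)^2\ge c.
\]
In that case the diameter is at least $\sqrt d(1-2s)=\sqrt d-t/(4\sqrt d)$. For $\eps<c$ it follows that $r_\cA(1-\eps)\ge\sqrt d-t/(4\sqrt d)$, and so $w_\cA(\eps)\ge t/(4\sqrt d)$. \qed

\section{Proof of Theorem~\ref{thm:bounded}}

In this section constants may depend on $d,K,\eps$, and $\kappa_0$ is taken sufficiently large. Write $r=r_\cA(\eps)$. We will often use
\begin{equation}
\label{eqn:kappa}
e+1/\delta=n^{1/\kappa},\qquad\kappa\le\log n,\qquad r^{-d}=n/\delta\le n^2 .
\end{equation}
In particular $n$ is large.

\subsection{Setup and proof outline}

We first extend $\cA$ to graphs of any order. For $H\in\cA$, let $H^\circ$ be $H$ with its isolated vertices deleted. Call a finite graph \emph{good} if it has a subgraph isomorphic to $H^\circ$ for some $H\in\cA$. Three facts are immediate:
\begin{itemize}
\item adding vertices or edges to a good graph leaves it good;
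\item deleting an isolated vertex from a good graph leaves it good;
\item a graph on exactly $n$ vertices is good if and only if it belongs to $\cA$.
\end{itemize}
Let $\eta_\lambda$ be a Poisson process of intensity $\lambda$ on $\Omega$, and put
\[
\pi(\lambda,s)=\P\big(G(\eta_\lambda,s)\text{ is good}\big).
\]
This is nondecreasing in both arguments. Realize $\eta_\lambda$ as an initial segment of an i.i.d.\ uniform sequence. Then
\begin{equation}
\label{eqn:depoisson}
\pi(\lambda,s)-\P(|\eta_\lambda|>n)\le\P(G_{n,s}\in\cA)\le\pi(\lambda,s)+\P(|\eta_\lambda|<n).
\end{equation}

Step 1 makes $\pi$ close to one by slightly increasing the intensity and the radius. Step 2 proves a differential inequality that exchanges intensity for radius. Step 3 uses it to bring the intensity back below $n$.

\subsection{Step 1: Adding points}

\begin{lemma}
\label{lem:adding}
There is $\tau\in[1/\kappa,\,C\log\kappa/\kappa]$ such that $\pi(e^\tau n,e^\tau r)\ge1-\eps/2$.
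\end{lemma}

\begin{proof}
\emph{Discretization.}
Let $\lambda_0=e^{1/\kappa}n$. By~\eqref{eqn:depoisson} and Chebyshev's inequality, $\pi(\lambda_0,r)\ge\eps-C\kappa^2/n$. Divide $\Omega$ into $m^d$ cells of side $b=1/m$, where $m=\lceil\kappa/r\rceil$. The number of points of $\eta_{\lambda_0}$ in a cell is Poisson with mean $p=\lambda_0b^d$, and
\[
\delta(2\kappa)^{-d}\le p\le2\delta\kappa^{-d}\le n^{-1/\kappa}.
\]
The last inequality holds because $\delta n^{1/\kappa}=e\delta+1\le eK+1$. Put $J=\lceil4\kappa\rceil$. A given cell contains more than $J$ points with probability at most $p^J\le n^{-4}$. Since $m^d\le n^3$, with probability at least $1-1/n$ no cell does.

Put
\[
M=J(1+\lceil\kappa\rceil),\qquad q_0=\frac{p}{M-J}.
\]
By~\eqref{eqn:kappa},
\begin{equation}
\label{eqn:bias}
\log(1/q_0)\le\log(1/\delta)+C\log\kappa\le C\,\frac{\log\kappa}{\kappa}\,\log n .
\end{equation}
Attach $M$ slots to each site of $\Z^d$. Under $\P_q$, the slots are open independently with probability $q$, and $\omega_i$ is the indicator that slot $i$ is open. For finite $\Lambda\subset\Z^d$, let $\mathsf G(\Lambda)$ be the graph on the open slots at sites of $\Lambda$, in which slots at sites $z,z'$ are adjacent when $b\|z-z'\|\le r+\sqrt d\,b$. For integers $t\ge0$ define
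\[
\Lambda_t=\{1-t,\ldots,m+t\}^d,\qquad E_t=\{\mathsf G(\Lambda_t)\text{ is good}\},\qquad v(t,q)=\P_q(E_t).
\]
The events $E_t$ are increasing, and $E_t\subseteq E_{t+1}$.

For $j<J$, the ratio of the $\mathrm{Bin}(M,q_0)$ probabilities of $j+1$ and $j$ is
\[
\frac{(M-j)q_0}{(j+1)(1-q_0)}\ge\frac{p}{j+1}.
\]
The right side is the same ratio for $\mathrm{Pois}(p)$. So $\mathrm{Bin}(M,q_0)$ stochastically dominates $\mathrm{Pois}(p)$ conditioned to be at most $J$. Conditionally on no cell having more than $J$ points, we can therefore couple the models so that the points of each cell are assigned to distinct open slots at the corresponding site of $\Lambda_0$. This embeds $G(\eta_{\lambda_0},r)$ in $\mathsf G(\Lambda_0)$. Consequently
\[
v(0,q_0)\ge\pi(\lambda_0,r)-1/n\ge\eps/2 .
\]

\emph{Approximate translation invariance.}
Put
\[
\nu=\lfloor n^{1/(4d)}\rfloor,\qquad T=2\nu^2,\qquad\sigma=\frac{B\log\kappa}{\kappa},\qquad q_1=e^\sigma q_0,
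\]
where the constant $B$ is chosen below. Once $B$ is fixed, we take $\kappa_0$ so large that $\sigma\le1$ and $q_1\le1/\kappa\le1/2$. We claim that
\begin{equation}
\label{eqn:claim}
v(T,q_1)\ge1-\eps/2 .
\end{equation}
Suppose not. Then $\eps/2\le v(t,q)\le1-\eps/2$ for all $0\le t\le T$ and $q_0\le q\le q_1$.

Let $D_t(q)=v(t+\nu,q)-v(t-\nu,q)$. The sum of $D_t(q)$ over the $\nu$ values $t=\nu,3\nu,\ldots,(2\nu-1)\nu$ telescopes, and is at most $1$. So one of these values satisfies $\int_{q_0}^{q_1}D_t(q)\,dq/q\le\sigma/\nu$. Fix this $t$. By Markov's inequality, the set
\[
S=\{q\in[q_0,q_1]:D_t(q)\le2/\nu\}
\]
has measure at least $\sigma/2$ with respect to $dq/q$.

Fix $q\in S$, and put $I_i=\E_q[\one_{E_t}(\omega_i-q)]$ for each slot $i$. For $z\in\{0,\ldots,\nu\}^d$ we have $\Lambda_{t-\nu}\subseteq\Lambda_t+z\subseteq\Lambda_{t+\nu}$. Both $E_t$ and its translate by $z$ thus lie between $E_{t-\nu}$ and $E_{t+\nu}$, and their symmetric difference has probability at most $2/\nu$. It follows that $|I_{i+z}-I_i|\le2/\nu$, where $i+z$ is the translated slot. Bessel's inequality gives $\sum_iI_i^2\le1$, and hence $\nu^d(I_i-2/\nu)_+^2\le1$. As $d\ge2$, we conclude that $\max_iI_i\le3/\nu$.

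Talagrand's inequality~\eqref{eqn:talagrand} and~\eqref{eqn:bias} now give, for $q\in S$,
\[
q\,\partial_qv(t,q)\ge c\,\frac{\log n}{\log(1/q_0)}\ge c\,\frac{\kappa}{\log\kappa},
\]
with $c$ independent of $B$. Since $v$ is nondecreasing in $q$, integration over $S$ gives $1\ge cB/2$. This is false for large $B$, which proves~\eqref{eqn:claim}.

\emph{Return to the Poisson model.}
A slot can be declared open when an independent Poisson variable of mean $-\log(1-q_1)$ is positive. So $\mathrm{Bin}(M,q_1)$ is stochastically dominated by $\mathrm{Pois}(p_1)$, where
\[
p_1=-M\log(1-q_1)\le\frac{Mq_1}{1-q_1}\le p\,e^{\sigma+C/\kappa}.
\]
Take a Poisson process with mean $p_1$ per cell on the cube formed by the cells indexed by $\Lambda_T$. We can couple it with the slots so that $\mathsf G(\Lambda_T)$ embeds in its geometric graph of radius $r+2\sqrt d\,b$. Shrink this cube to $\Omega$, which only reduces distances. By~\eqref{eqn:claim},
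\[
\pi\big(p_1(m+2T)^d,\ r+2\sqrt d\,b\big)\ge1-\eps/2.
\]
Finally, $b\le r/\kappa$ and $T/m\le2n^{1/(2d)}r/\kappa\le C/\kappa$. The intensity above is therefore at most $e^{\sigma+C/\kappa}n$, and the radius is at most $e^{C/\kappa}r$. Take $\tau=\sigma+C/\kappa$ with $C\ge1$.
\end{proof}

\subsection{Step 2: Exchanging points for radius}

For a finite configuration $\eta$, let $R(\eta)\in[0,\infty]$ be the least $s$ for which $G(\eta,s)$ is good. On configurations of a given size, either $R\equiv\infty$ or $R/2$ satisfies~\eqref{eqn:lipschitz}. In the second case $\sum_i\|\nabla_iR\|\le2$ almost everywhere.

Fix a nondecreasing $C^1$ function $\psi$ that equals $0$ on $[-\infty,0]$ and $1$ on $[r/\kappa,\infty)$, and put
\[
u(\lambda,s)=\E\,\psi\big(s-R(\eta_\lambda)\big).
\]
Conditioning on $|\eta_\lambda|$ shows that $u$ is $C^1$. Also
\begin{equation}
\label{eqn:sandwich}
\pi(\lambda,s-r/\kappa)\le u(\lambda,s)\le\pi(\lambda,s).
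\end{equation}

\begin{lemma}
\label{lem:exchange}
There is $L\le C\kappa^{1/d}$ such that, for $n/2\le\lambda\le2n$ and $0<s\le3r$,
\[
\lambda\,\partial_\lambda u\le Lr\,\partial_su+2/n .
\]
\end{lemma}

\begin{proof}
Write $\eta=\eta_\lambda$, and let $\eta+x$ be $\eta$ with the point $x$ added. Define
\[
g(x)=\psi\big(s-R(\eta+x)\big)-\psi\big(s-R(\eta)\big).
\]
This is a Lipschitz function from $\Omega$ to $[0,1]$. By the formulas~\eqref{eqn:poisson},
\begin{equation}
\label{eqn:derivatives}
\partial_\lambda u=\E\int_\Omega g,\qquad
\lambda\,\E\,\TV(g)=\E\sum_{x\in\eta}\big\|\nabla_x\psi(s-R(\eta))\big\|\le2\,\E\,\psi'(s-R(\eta))=2\,\partial_su .
\end{equation}
It remains to bound $\int g$ by $\TV(g)$.

\emph{The function $g$ vanishes on the vacant set.}
Suppose $x$ is at distance more than $s$ from $\eta$. If $R(\eta+x)\le s$, then $x$ is isolated at that radius and can be deleted, so $R(\eta)=R(\eta+x)$. If $R(\eta+x)>s$, then also $R(\eta)>s$. In both cases $g(x)=0$.

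\emph{The vacant set meets every cell substantially.}
Let $\ell_0=A\kappa^{1/d}r$, with $A\ge18$ a constant chosen below. Then $\ell_0\le A(K\log n/n)^{1/d}\le1$. Partition $\Omega$ into congruent cubic cells $\Delta$ of side $\ell\in[\ell_0,2\ell_0]$. Each cell contains $N=\lfloor\ell/(9r)\rfloor^d$ disjoint boxes of side $9r$, where
\[
N\ge\big(\ell/(18r)\big)^d\ge(A/18)^d\kappa.
\]
If a box contains no point of $\eta$, then $g=0$ on the concentric cube of side $r$. The boxes are occupied independently, with a common probability $\theta$ satisfying
\[
\theta\le2\cdot9^d\delta,\qquad1-\theta\ge\exp(-2\cdot9^dK)=:2\beta .
\]
We claim that, for a given cell,
\begin{equation}
\label{eqn:vacant}
\P(\text{fewer than $\beta N$ of its boxes are empty})\le\exp\big(-cN\log(e+1/\delta)\big).
\end{equation}
Let $\delta_0$ be a small constant depending on $d$. If $\delta\le\delta_0$, note that the event requires at least $N/2$ occupied boxes. Its probability is then at most $2^N\theta^{N/2}\le\delta^{N/4}$. If $\delta>\delta_0$, the Chernoff bound gives probability at most $e^{-\beta N/4}$, while $\log(e+1/\delta)\le C$. This proves~\eqref{eqn:vacant}.

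By the definition of $\kappa$, the right side of~\eqref{eqn:vacant} is at most $n^{-4}$ when $A$ is large. There are at most $r^{-d}\le n^2$ cells. So with probability at least $1-n^{-2}$, the function $g$ vanishes on a fraction at least $\beta18^{-d}$ of every cell.

\emph{Averaging over cells.}
On this event, let $\bar g_\Delta$ be the average of $g$ over $\Delta$. Where $g$ vanishes we have $|g-\bar g_\Delta|=\bar g_\Delta$. By~\eqref{eqn:poincare},
\[
\beta18^{-d}\int_\Delta g\le\int_\Delta|g-\bar g_\Delta|\le C\ell\,\TV(g;\Delta).
\]
Sum over cells, and use $\int g\le1$ on the complementary event. This gives
\[
\E\int_\Omega g\le C\ell\,\E\,\TV(g)+n^{-2}.
\]
Multiplying by $\lambda\le2n$ and applying~\eqref{eqn:derivatives} proves the lemma.
\end{proof}

\subsection{Step 3: Completing the proof}

Let $s_0=e^\tau r+r/\kappa$. By Lemma~\ref{lem:adding} and~\eqref{eqn:sandwich}, $u(e^\tau n,s_0)\ge1-\eps/2$. Follow the curve
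\[
t\mapsto\big(e^{\tau-t}n,\ s_0+Lrt\big),\qquad0\le t\le2\tau .
\]
It ends at intensity $e^{-\tau}n$ and radius
\[
r'=s_0+2Lr\tau\le r\big(1+C\kappa^{1/d-1}\log\kappa\big).
\]
For large $\kappa_0$ the whole curve lies in the range of Lemma~\ref{lem:exchange}, so the derivative of $u$ along it is at least $-2/n$. Hence $\pi(e^{-\tau}n,r')\ge1-\eps/2-4\tau/n$.

By Chebyshev's inequality,
\[
\P(|\eta_{e^{-\tau}n}|>n)\le\frac{C}{n\tau^2}\le\frac{C(\log n)^2}{n}.
\]
Now~\eqref{eqn:depoisson} gives $\P(G_{n,r'}\in\cA)\ge1-\eps$. That is, $r_\cA(1-\eps)\le r'$. \qed

\section{Proofs of Theorem~\ref{thm:classification} and Corollary~\ref{cor:containment}}

\subsection{Polynomially small average degree}

Let $S_j$ be the number of sets of $j+1$ vertices that induce a connected subgraph of $G_{n,r}$. Such a set lies within distance $jr$ of each of its points, so
\begin{equation}
\label{eqn:connected}
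\E S_j\le C_j\,n\delta^j ,
\end{equation}
where $C_j$ depends only on $j$ and $d$.

\begin{lemma}
\label{lem:sparse}
Let $r,r'$ depend on $n$, with $\liminf r'/r>1$, and put $\delta=nr^d$ and $\delta'=n(r')^d$. Suppose that $\delta'\to0$, that $\delta\le n^{-\alpha}$ for a fixed $\alpha>0$, and that for every integer $j\ge1$ either $n\delta^j\to0$ or $n(\delta')^j\to\infty$. If $\P(G_{n,r}\in\cA_n)\ge\eps$ for a fixed $\eps>0$ and monotone properties $\cA_n$, then $\P(G_{n,r'}\in\cA_n)\to1$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a connected graph on $j+1\ge2$ vertices. Let $N_\Gamma$ count the induced copies of $\Gamma$ in $G_{n,r}$, and let $Z_\Gamma$ count the components isomorphic to $\Gamma$. Define
\[
c_\Gamma=\frac1{(j+1)!}\,\mathrm{Leb}\big\{y\in(\R^d)^j:G((0,y_1,\ldots,y_j),1)\cong\Gamma\big\}.
\]
Boundary effects are negligible because $r\to0$, so scaling gives $\E N_\Gamma=(c_\Gamma+o(1))n\delta^j$. If $c_\Gamma=0$, then $N_\Gamma=0$ almost surely.

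Disjoint vertex sets contribute independently to $N_\Gamma$. The union of two intersecting copies is a connected set with between $j+1$ and $2j+1$ vertices. Thus~\eqref{eqn:connected} gives $\Var(N_\Gamma)=O(n\delta^j)$. A copy that is not a component extends to a connected set of $j+2$ vertices, so $0\le N_\Gamma-Z_\Gamma\le(j+2)S_{j+1}$. Together these facts give
\begin{equation}
\label{eqn:counts}
Z_\Gamma=(c_\Gamma+o_{\P}(1))\,n\delta^j+O_{\P}\big(\sqrt{n\delta^j}\big).
\end{equation}
The same holds, with $\delta'$ in place of $\delta$, for the component counts $Z'_\Gamma$ of an independent graph $G'\sim G_{n,r'}$.

Let $j_0$ be the least $j$ with $n\delta^j\to0$; it exists because $\delta\le n^{-\alpha}$. By~\eqref{eqn:connected}, with probability tending to one all components of $G_{n,r}$ have at most $j_0$ vertices. For $1\le j<j_0$ we have $n(\delta')^j\to\infty$ and $\limsup(\delta/\delta')^j<1$. So~\eqref{eqn:counts} shows that, with probability tending to one, $Z_\Gamma\le Z'_\Gamma$ for each of the finitely many connected $\Gamma$ with between $2$ and $j_0$ vertices.

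On these events, map the nontrivial components of $G_{n,r}$ to distinct isomorphic components of $G'$, and map the isolated vertices to the vertices left over. This embeds $G_{n,r}$ as a spanning subgraph of $G'$. By independence and monotonicity,
\[
\eps\,\P(G'\notin\cA_n)\le\P(G_{n,r}\in\cA_n,\ G'\notin\cA_n)\to0 .\qedhere
\]
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:classification}}

Fix $\eps\in(0,1/4]$, and consider monotone properties $\cA_n$ along any sequence $n\to\infty$. Write
\[
r=r_{\cA_n}(\eps),\qquad\delta=nr^d,\qquad\kappa=\frac{\log n}{\log(e+1/\delta)},\qquad\gamma_n=\frac{r_{\cA_n}(1-\eps)}{r}.
\]
Every subsequence has a further subsequence of one of three kinds.
\begin{enumerate}
\item $\delta\to\infty$. Then $\gamma_n\to1$ by~\eqref{eqn:dense}.
\item $\delta$ is bounded and $\kappa\to\infty$. Then $\gamma_n\to1$ by Theorem~\ref{thm:bounded}.
\item $\kappa$ is bounded, and $n\delta^j$ converges to some $a_j\in[0,\infty]$ for every $j\ge1$. Then $\delta\le n^{-\alpha}$ for some $\alpha>0$ and all large $n$.
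\end{enumerate}

\paragraph{Part (a).}
For each $n$ there are finitely many properties, and each has a finite ratio because $r_\cA(\eps)>0$. If (a) failed, there would therefore be a sequence with $n\to\infty$ and $\gamma_n\to\infty$. We may assume it is of the third kind. Apply Lemma~\ref{lem:sparse} with $r'=\min\{\sqrt{\gamma_n},\log n\}\,r$. Its hypotheses hold, since $\delta'\to0$, and since $a_j>0$ implies $n(\delta')^j\to\infty$. We obtain $r_{\cA_n}(1-\eps)\le r'$ for large $n$, that is, $\gamma_n\le\sqrt{\gamma_n}$. This is a contradiction.

\paragraph{Part (b).}
By part (a), $\delta\asymp\bar\delta_n$. Along a subsequence of the third kind, the hypothesis of (b) then gives $a_j\in\{0,\infty\}$ for all $j$. Lemma~\ref{lem:sparse} applies with $r'=(1+\xi)r$ for any fixed $\xi>0$, so $\gamma_n\to1$. Every subsequence thus has a further subsequence along which $\gamma_n\to1$. \qed

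\subsection{Proof of Corollary~\ref{cor:containment}}

Suppose $v_n\to\infty$, and fix $k\ge1$. If $n\bar\delta_n^{\,k}$ were bounded along a subsequence, then $n\bar\delta_n^{\,k+1}\to0$ along it. By~\eqref{eqn:connected}, at radius $r_{\cA_n}(1/2)$ there would be no connected set of $k+2$ vertices, with probability tending to one. This is impossible, since a copy of $H_n$ is present with probability at least $1/2$. So $n\bar\delta_n^{\,k}\to\infty$ for every $k$, and Theorem~\ref{thm:classification}(b) applies.

If $v_n\not\to\infty$, then along a subsequence $H_n$ is a fixed graph $H$, say on $k+1$ vertices. By~\eqref{eqn:poissonlimit}, along this subsequence $\bar\delta_n\asymp n^{-1/k}$ and
\[
\frac{r_{\cA_n}(1-\eps)}{r_{\cA_n}(\eps)}\to\Big(\frac{\log\eps}{\log(1-\eps)}\Big)^{1/(kd)}>1 . \qquad\qed
\]

\section{Technical results}

\paragraph{Sobolev and Poincar\'e inequalities.}
Let $\Delta\subset\R^d$ be a cube of side $\ell$, and let $g$ be Lipschitz on $\Delta$ with average $\bar g_\Delta$. The Sobolev--Poincar\'e inequality \citep[see][]{leoni2017} states that
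\begin{equation}
\label{eqn:sobolev}
\|g-\bar g_\Delta\|_{L^{d'}(\Delta)}\le C\,\TV(g;\Delta).
\end{equation}
By H\"older's inequality it implies
\begin{equation}
\label{eqn:poincare}
\int_\Delta|g-\bar g_\Delta|\le C\ell\,\TV(g;\Delta).
\end{equation}

\paragraph{Poisson formulas.}
For bounded measurable $f$ and nonnegative measurable $\phi$,
\begin{equation}
\label{eqn:poisson}
\frac{d}{d\lambda}\E f(\eta_\lambda)=\E\int_\Omega\big(f(\eta_\lambda+x)-f(\eta_\lambda)\big)\,dx,
\qquad
\E\sum_{x\in\eta_\lambda}\phi(x,\eta_\lambda)=\lambda\,\E\int_\Omega\phi(x,\eta_\lambda+x)\,dx .
\end{equation}
The second identity is the Mecke equation \citep[see][]{last2017}. Both follow by conditioning on the number of points.

\paragraph{Talagrand's inequality.}
Let $E$ be a nontrivial increasing event depending on finitely many independent Bernoulli variables $\omega_i$ of mean $q\le1/2$. Put $I_i=\E_q[\one_E(\omega_i-q)]$, which equals $(1-q)\,\P_q(E\text{ holds and }i\text{ is pivotal})$. Theorem 1.1 of \citet{talagrand1994}, combined with the Margulis--Russo formula, gives a universal constant $c>0$ such that
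\begin{equation}
\label{eqn:talagrand}
q\,\frac{d}{dq}\P_q(E)\ge c\,\frac{\log(1/\max_iI_i)}{\log(1/q)}\,\P_q(E)\big(1-\P_q(E)\big).
\end{equation}

\paragraph{Poisson limit for small subgraphs.}
Suppose $n\delta^k\to a\in(0,\infty)$ for an integer $k\ge1$. Then the counts $N_\Gamma$ of the connected graphs $\Gamma$ on $k+1$ vertices converge jointly to independent Poisson variables with means $ac_\Gamma$ \citep[Chapter~3]{penrose2003}. Hence, for a connected graph $H$ on $k+1$ vertices,
\begin{equation}
\label{eqn:poissonlimit}
\P(G_{n,r}\text{ contains a copy of }H)\to1-\exp\Big(-a\sum_{\Gamma\supseteq H}c_\Gamma\Big).
\end{equation}
The sum runs over the isomorphism classes on $k+1$ vertices that contain a copy of $H$. It is positive because it includes the complete graph. This result is used only for the coarse examples in Corollary~\ref{cor:containment}.

\end{document}
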